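# Wild ramification in the preimage fields of postcritically finite maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** The iterated preimages of a general point under a postcritically finite map generate a finitely ramified extension of a number field. Bridy, Ingram, Jones, Juul, Levy, Manes, Rubinstein-Salzedo and Silverman conjectured that this extension is never tame. We prove this for all polarized endomorphisms of smooth projective varieties, and we show that the extension is deeply ramified at a prime depending only on the map. For rational functions we also determine the exact exponential growth rate of the root discriminants.

## 1. Introduction

Let $X$ be a smooth, geometrically irreducible projective variety of dimension $N\ge1$ over a number field $K$. Let $f:X\to X$ be *polarized*: $f^*H\cong H^{\otimes q}$ with $H$ ample and $q\ge2$. Its degree is $d=q^N$. Every endomorphism of $\mathbb P^N$ of degree greater than one is polarized.

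Call $f$ *postcritically finite* (PCF) if $P=\bigcup_{n\ge1}f^n(\operatorname{Crit}f)$ is a finite union of hypersurfaces. For $\alpha\in X(K)$, put $K_n=K(f^{-n}(\alpha))$ and $K_\infty=\bigcup K_n$.

If $f$ is PCF and $\alpha\notin P$, only finitely many primes ramify in $K_\infty$ [AHM; B+, Theorem 3]. Aitken, Hajir and Maire [AHM] raised the possibility of constructing infinite, finitely and *tamely* ramified extensions in this way. Bridy et al. conjectured that some prime always ramifies wildly [B+, Conjecture 6].

For a finite extension $M/F$ of $p$-adic fields with different $\mathfrak D_{M/F}$, write $\operatorname{dif}(M/F)=|\mathfrak D_{M/F}|^{-1}$, where $|p|=1/p$. Classically,
$$\operatorname{dif}(M/F)\le p\,|e(M/F)|^{-1}.\tag{1.1}$$
An algebraic extension of $F$ is *deeply ramified* if $\operatorname{dif}$ is unbounded on its finite subextensions [CG]. This property is unaffected by finite base change. By (1.1), it implies infinite wild ramification.

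**Previous results.** The known cases of the conjecture concern special maps.

- Unicritical polynomials were studied in [AHPW], and Adams [Ad] treated PCF polynomials of prime-power degree.
- Feiner [Fe] treated PCF polynomials with potential good reduction at a prime dividing $d$, and asked about bad reduction.
- Hamblen and Jones [HJ] proved deep ramification for Chebyshev maps, flexible Lattès maps, and functions of $z^m$ for which $0$ and $\infty$ are periodic.
- The preprint [IE] proves that the towers attached to a class of monic integral polynomials are either unramified or deeply ramified.

To my knowledge the conjecture was open even for quadratic rational functions.

**New results.** In §2 we attach to $f$ an explicit algebraic number $\lambda_f$. It is defined up to roots of unity, and some power of it lies in $K^\times$.

**Theorem A.** *Let $f$ be polarized and PCF. There is a finite place $v$ of $K$ with $|\lambda_f|_v<1$. For every such $v$, and every $\alpha\in X(K)$ whose backward orbit is not contained in $P$, the extension $K_\infty/K$ is deeply ramified at $v$. In particular, it is infinitely wildly ramified there.*

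A *random backward orbit* $(x_n)$ of $x_0$ is obtained by choosing $x_{n+1}$ uniformly among the $d$ preimages of $x_n$, counted with multiplicity. A point of $\mathbb P^1$ is *exceptional* if its backward orbit is finite. Let $\operatorname{rd}$ denote the root discriminant and $h$ the absolute logarithmic Weil height.

**Theorem B.** *Let $f\in K(z)$ be PCF of degree $d\ge2$, and let $\alpha\in\mathbb P^1(K)$ be non-exceptional.*

1. *For every finite place $v$, almost every backward orbit of $\alpha$ in $\mathbb P^1(\overline{K_v})$ satisfies*
$$\lim_{n\to\infty}\frac1n\log\operatorname{dif}(K_v(x_n)/K_v)=\max\{0,-\log|\lambda_f|_v\}.$$
2. *Counting preimages with multiplicity,*
$$\lim_{n\to\infty}\frac1{nd^n}\sum_{f^n(x)=\alpha}\log\operatorname{rd}K(x)=h(\lambda_f)\ge\tfrac12\log d.$$

For polynomials $\lambda_f=d$. Thus every prime dividing $d$ is deeply ramified, whatever the reduction type. If $f^n(z)-\alpha$ is irreducible for all $n$, its root field has root discriminant $d^{\,n+o(n)}$. Lattès maps attain the lower bound in (2).

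**Corollary C.** *Let $f\in K(z)$ be any rational function of degree at least two, and let $\alpha$ be non-exceptional. Then $K_\infty/K$ is not both finitely and tamely ramified, and $\operatorname{rd}K_n\to\infty$.*

*Proof.* If $f$ is PCF, apply Theorem A. Otherwise infinitely many primes ramify [B+, Theorem 5]. Each prime $\mathfrak p$ ramified in the Galois extension $K_n/K$ contributes a factor of at least $(\mathrm N\mathfrak p)^{1/(2[K:\mathbb Q])}$ to $\operatorname{rd}K_n$. ∎

**Scope.** As printed, the conjecture allows the identity map, so some hypothesis on $f$ is needed. I do not treat non-polarized maps or base fields other than number fields.

The residue characteristic in Theorem A is at most $d$, since no larger prime divides $[K_n:K]$. I do not prove in general that it can be chosen to divide $d$, which is the form of [AHM, Question 7.1].

Not every place dividing $d$ works. The degree-five Lattès map induced by $2+i$ on $y^2=x^3+x$ gives finite ramification at the place above $5$ where $2+i$ is a unit, because the isogeny is étale there.

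**Method.** Benedetto and Ih [BI] use the *distortion* $\delta=\log(r\|g'\|_r/\|g\|_r)$ of a $p$-adic power series $g$ on a disc of radius $r$. The idea of their Lemma 5.2, which goes back to [BIJL], is that contraction which attracts no critical orbit must be paid for by distortion. In turn, $\delta\ge\log|m|$, where $m$ is the Weierstrass degree. They use this to exclude PCF parameters.

We use the same mechanism to force ramification. By the product formula, a PCF map contracts on average at some finite place. If the differents there were bounded, almost all inverse branches would satisfy a uniform derivative bound (§4). The distortion–degree inequality shows that this is incompatible with contraction (§5).

The use of differentials in §4 is inspired by Fontaine [Fo] and by the Faltings extension in $p$-adic Hodge theory. The counting of inverse branches in §5 is in the spirit of Lyubich and Briend–Duval.

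## 2. The number $\lambda_f$

From now on $f$ is polarized and PCF. Let $\mathcal R$ be its ramification divisor. The operator $d^{-1}f_*$ divides $H$-degrees of divisors by $q$. It therefore has spectral radius at most $1/q$ on the finite-dimensional space of divisors supported on $P$. Hence
$$\Delta=\sum_{n\ge1}d^{-n}f^n_*\mathcal R=(d-f_*)^{-1}f_*\mathcal R$$
is an effective $\mathbb Q$-divisor over $K$ with support $P$.

Pushing forward $K_X\sim f^*K_X+\mathcal R$ gives $(d-f_*)(K_X+\Delta)\sim_{\mathbb Q}0$. The eigenvalues of $f^*$ on $H^1$ and $H^2$ have moduli $\sqrt q$ and $q$ [Se]. So $f^*$ and $f^*-1$ are bijective on $\operatorname{Pic}(X_{\overline K})\otimes\mathbb Q$. Since $f_*f^*=d$, we get $K_X+\Delta\sim_{\mathbb Q}0$.

Choose $\nu\ge1$ and a rational $\nu$-canonical form $\omega$ over $K$ with divisor $-\nu\Delta$. Put $\psi=f^*\omega/\omega$. Then
$$f_*\operatorname{div}\psi=\nu(-d\Delta+f_*\mathcal R+f_*\Delta)=0,$$
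so the norm of $\psi$ under $f$ is a constant in $K^\times$. Define $\lambda_f$ by
$$\prod_{f(y)=x}\psi(y)=\lambda_f^{\nu d}.\tag{2.1}$$

For a polynomial, $\infty$ has coefficient $1$ in $\Delta$. Thus $\psi(\infty)=d^\nu$ and $\lambda_f=d$. For a Lattès map induced by $z\mapsto az+b$, the form $\omega$ comes from the invariant differential. Then $\lambda_f=a$, which has height $\frac12\log d$.

**Lemma 2.1.** *At every archimedean place, $|\lambda_f|_v\ge\sqrt d$. Consequently $|\lambda_f|_v<1$ at some finite place.*

*Proof.* The complex equilibrium measure $\mu$ is invariant, satisfies $f^*\mu=d\mu$, and integrates quasi-plurisubharmonic functions. Its $N$ Lyapunov exponents are at least $\frac12\log q$ [BD, Gu]. In particular $\log\|\omega\|$ is integrable, and
$$\tfrac12\log d\le\int\log\|\det Df\|\,\mathrm d\mu=\frac1\nu\int\log|\psi|\,\mathrm d\mu=\log|\lambda_f|_v.\tag{2.2}$$
The second assertion follows from the product formula. ∎

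**Local notation.** Fix a finite place $v$ and a finite extension $F$ of $K_v$, with uniformizer $\pi$. Let $\mathcal O$ be the valuation ring of $\overline F$, and put
$$\ell=\log|\lambda_f|_v.$$
Embed $X$ over $F$ in a projective space, with image in no coordinate hyperplane. An *integral chart* at $x$ is a standard affine chart in which $x$ has coordinates in $\mathcal O$. The maximum norm in such a chart defines a norm on $T_xX$, and open balls $B(x,r)\subset X$ for $r\le1$.

Let $Y=\nu^{-1}\log\|\omega\|+\text{const}$, with the constant chosen so that $Y\ge0$. This is a local height function for $\Delta$. For a backward orbit of $x_0\notin P$, put
$$S_n=\log\|\det D_{x_n}f^n\|=\frac1\nu\sum_{i=1}^n\log|\psi(x_i)|+Y(x_n)-Y(x_0).\tag{2.3}$$

**Lemma 2.2.** *For a random backward orbit of $x_0\in X(\overline F)\setminus P$:*

1. $\sup_n\mathbb E\,Y(x_n)^4<\infty$.
2. *$\mathbb E S_n=n\ell+O(1)$, and $S_n/n\to\ell$ almost surely.*
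3. *If $\ell<0$, there is $T_0$, independent of $x_0$, such that $\Pr(\sup_nS_n\le T_0)\ge\frac12$.*

*Proof.* Both $d^{-m}f^m_*\Delta\le Cq^{-m}\Delta$ and $\Delta\le C(f^m)^*\Delta$ hold with $C$ independent of $m$. The second uses $f(P)\subset P$. Functoriality of local heights gives
$$\mathbb EY(x_m)\le Cq^{-m}Y(x_0)+O_m(1),\qquad Y(x_m)\le CY(x_0)+O_m(1).$$
For a large fixed $m_0$, it follows that $\mathbb EY(x_{m_0})^a\le\frac12Y(x_0)^a+O(1)$ for $a=1$ and $a=4$, uniformly in $x_0$. Iterating gives (1).

By (2.1), the variables $\nu^{-1}\log|\psi(x_i)|-\ell$ are martingale differences. They are $O(1+Y(x_{i-1}))$, because $\operatorname{div}\psi$ is supported on $f^{-1}(P)$. Now (2) follows from (1), (2.3), the martingale strong law and Borel–Cantelli.

For (3), note that $\mathbb EY(x_m)\le Y(x_0)+O(1)$, uniformly in $x_0$ and in multiples $m$ of $m_0$. So we can fix $m$ with $\mathbb ES_m\le-1$ for all $x_0$. Since $\|\det Df\|$ is bounded, there is $A>0$ with $S_i\le A$ for $i\le m$.

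The bounded variable $\max\{S_m,-d^m(A+1)\}$ still has mean at most $-1$, because each outcome has probability $d^{-m}$. Azuma's inequality, applied to successive blocks of length $m$, gives
$$\Pr(S_{km}>T)\le e^{-c(T+k)^2/k}\qquad(T\ge0),$$
with $c>0$ independent of $x_0$. The sum over $k\ge1$ tends to $0$ as $T\to\infty$. Take $T_0=T+A$ with $T$ large. ∎

## 3. Differentials of algebraic numbers

Let $\Omega=\Omega_{\mathcal O/\mathcal O_F}$. Let $\chi$ be the cyclotomic character, and fix compatible primitive roots of unity $\zeta_{p^k}$. We use four known results.

**(F)** [Fo, §1] The rule $\kappa(a/p^k)=a\,\mathrm d\zeta_{p^k}/\zeta_{p^k}$, for $a\in\mathcal O$, defines an $\mathcal O$-linear surjection $\kappa:\overline F\to\Omega$. Its kernel is $\{|b|\le\rho\}$ for some $\rho\in p^{\mathbb Q}$. It satisfies $\sigma\kappa(b)=\kappa(\chi(\sigma)\sigma b)$ for $\sigma\in\operatorname{Gal}(\overline F/F)$.

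**(GR)** [GR, Theorem 6.5.20] If $V$ is the valuation ring, of any rank, of a valued extension of the algebraically closed field $\overline F$, then $\Omega_{V/\mathcal O}$ is a torsion-free $V$-module.

**(Ax)** [Ax] Let $F\subset M\subset\overline F$. If all conjugates of $b\in\overline F$ over $M$ lie within distance $r$ of $b$, then some element of $M$ lies within distance $p^2r$ of $b$.

**(T)** [Ta, §3.1; BC, §4.1] Let $t_k:\mathbb Q_p(\mu_{p^\infty})\to\mathbb Q_p(\mu_{p^k})$ be the normalized trace, and let $\chi(\sigma_k)=1+p^k$. For all large $k$,
$$|t_kb|\le C|b|,\qquad |b-t_kb|\le C|\sigma_kb-b|,$$
with $C$ independent of $k$ and $b$.

Define the *size* of an element of $\Omega$ by $\|\kappa(b)\|=\max\{1,|b|/\rho\}$. Size is ultrametric, and $\|a\tau\|=\max\{1,|a|\|\tau\|\}$ for $a\in\mathcal O$.

For $x\in X(\overline F)$, let $\mathrm dx$ be the vector of differentials of its coordinates in an integral chart. Let $j(x)$ be the largest size of an entry. By the quotient rule, $j(x)$ does not depend on the chart. Since the different annihilates $\Omega_{\mathcal O_M/\mathcal O_F}$,
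$$j(x)\le\operatorname{dif}(F(x)/F).\tag{3.1}$$

For the rest of this section and the next, fix a field $F^{\rm ur}\subset L\subset\overline F$ and a number $R\in p^{\mathbb Q}$ such that
$$\operatorname{dif}(M/F)\le R\quad\text{for every finite }M/F\text{ inside }L.\tag{3.2}$$
Put $L_k=L(\mu_{p^k})$ and $G_k=\operatorname{Gal}(\overline F/L_k)$.

**Lemma 3.1.** *There are integers $c,k_0$, depending only on $L$ and $N$, with the following property. Let $k\ge k_0$, and let $\Lambda\subset\overline F^{\,N}$ be a $G_k$-stable $\mathcal O$-lattice. If $b\in\overline F^{\,N}$ satisfies $\chi(\sigma)\sigma b-b\in\Lambda$ for all $\sigma\in G_k$, then $b\in p^{-k-c}\Lambda$.*

*Proof.* We first find a basis $e_1,\dots,e_N$ of $L_k^N$ such that
$$p^{c'}\Lambda\subset\bigoplus\mathcal Oe_i\subset p^{-c'}\Lambda,$$
with $c'$ depending only on $N$. Choose $a\in p^{\mathbb Z}$ with $a\mathcal O\subset\operatorname{pr}_1\Lambda\subset p^{-1}a\mathcal O$, and a vector of $\Lambda$ with first coordinate $a$.

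Suppose a vector of $p^{-2(t-1)}\Lambda$ has its first $t$ coordinates in $L_k$. Among vectors of that lattice with the same first $t$ coordinates, the next coordinate ranges over a $G_k$-stable disc. By (Ax), we can move that coordinate into $L_k$ while keeping the first $t$ coordinates and remaining in $p^{-2t}\Lambda$. This produces $e_1\in L_k^N\cap p^{-2N}\Lambda$ with first coordinate $a$. Induction applied to $\Lambda\cap\ker\operatorname{pr}_1$ gives the other basis vectors.

It now suffices to treat $N=1$ and $\Lambda=\mathcal O$. By (Ax) over $L(\mu_{p^\infty})$, we may assume that $b\in L(\mu_{p^\infty})$ and $|\chi(\sigma)\sigma b-b|\le p^2$.

By (3.2), the field $F_0=L\cap\mathbb Q_p(\mu_{p^\infty})$ is finite over $\mathbb Q_p$. The fields $L$ and $\mathbb Q_p(\mu_{p^\infty})$ are linearly disjoint over $F_0$. Write $b=\sum u_ib_i$, where $b_i\in\mathbb Q_p(\mu_{p^\infty})$ and $(u_i)$ is an integral basis of a finite extension of $F_0$ inside $L$.

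The trace-dual basis lies in the inverse different, so it is bounded in terms of $L$. Hence so are the coordinate maps $b\mapsto b_i$. For large $k$, the automorphism $\sigma_k$ extends to an element of $G_k$. Therefore
$$|(1+p^k)\sigma_kb_i-b_i|\le C.$$
Applying $t_k$ gives $|t_kb_i|\le Cp^k$. Also, (T) gives $|b_i-t_kb_i|\le C\max\{1,p^{-k}|b_i|\}$. For large $k$ these imply $|b_i|\le Cp^k$, and so $|b|\le Cp^k$. ∎

## 4. Bounded differents give uniform derivative bounds

An *$L$-disc* is a map $\beta:\{|T|\le1\}\to X$ given in a standard affine chart by power series in $\mathcal O_M\langle T\rangle$, for some finite $M/F$ inside $L$. The essential point below is that the constant does not depend on the iterate.

**Proposition 4.1.** *There is $C_1\ge1$, depending only on $F,L,R,N$, with the following property.*

*Let $\varphi$ be an iterate of $f$, and fix an ultrafilter on a set $I$. For $i\in I$, let $x_i\in X(\overline F)$, let $\beta_i$ be an $L$-disc, and let $y_i=\beta_i(\theta_i)$. Here $\theta_i=w_i\zeta_{p^{k_i}}$, where $k_i\ge k_0$ and $w_i$ is a root of unity of order prime to $p$. Assume:*

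- *(a) each proper closed subset of $X_{\overline F}$ contains neither $x_i$ nor $y_i$ for almost all $i$;*
- *(b) if $u\in\overline F(X)$ and $|u(x_i)|\le1$ for almost all $i$, then $|u(y_i)|\le1$ for almost all $i$;*
- *(c) $j\le R$ on $\{x_i\}\cup\varphi^{-1}(x_i)$.*

*Then for almost all $i$ and every $y'\in\varphi^{-1}(y_i)$, the map $A_{y'}=(D_{y'}\varphi)^{-1}$ satisfies*
$$\|A_{y'}\beta_i'(\theta_i)\|\le C_1\max\{1,p^{-k_i}\|A_{y'}\|\}.$$

*Proof.* Write $\equiv$ for congruence modulo elements of size at most $R$, coordinatewise for vectors. For $b\in T_yX$, the condition $\mathrm dy\equiv\kappa(b)$ does not depend on the integral chart.

*Step 1. For almost all $i$, writing $y=y_i$, there is $b\in T_yX$ with*
$$\mathrm dy\equiv\kappa(b),\qquad \mathrm dy'\equiv\kappa(A_{y'}b)\quad\text{for all }y'\in\varphi^{-1}(y).\tag{4.1}$$

By (a), evaluation at $(x_i)$ and at $(y_i)$ gives two embeddings $\iota,\iota'$ of $\overline F(X)$ into the ultrapower of $\overline F$. Extend them to an algebraic closure $E$ of $\overline F(X)$. Let $V,V'\subset E$ be the inverse images of the ultrapower of $\mathcal O$. These are valuation rings.

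By (b), $V\cap\overline F(X)\subset V'\cap\overline F(X)$. So some localization of $V$ extends $V'\cap\overline F(X)$. All extensions of a valuation to $E$ are conjugate, so we may choose the extension of $\iota'$ in such a way that $V\subset V'$.

Consider the generic point in $X(E)$ and all its preimages under $\varphi$. For each, choose a chart in which its coordinates lie in $V$. List all these coordinates as $u_1,\dots,u_s$. Their differentials span the $N$-dimensional space $\Omega_{E/\overline F}$. After choosing $N$ of them with largest determinant and renumbering, we have
$$\mathrm du_a=\sum_{t=1}^Nc_{at}\,\mathrm du_t\quad\text{in }\Omega_{E/\overline F},\qquad c_{at}\in V.\tag{4.2}$$
By (GR), these identities hold in $\Omega_{V/\mathcal O}$.

The sequence $V\otimes_{\mathcal O}\Omega\to\Omega_{V/\mathcal O_F}\to\Omega_{V/\mathcal O}\to0$ is exact. By (F), finitely generated submodules of $\Omega$ are cyclic. Hence
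$$\mathrm du_a-\sum_tc_{at}\,\mathrm du_t=c_a\,\kappa(\tau_a)\quad\text{in }\Omega_{V/\mathcal O_F},\tag{4.3}$$
for some $c_a\in V$ and $\tau_a\in\overline F$.

Each of $\iota,\iota'$, followed by $\mathrm d$, is an $\mathcal O_F$-derivation from $V$ to the ultrapower of $\Omega$. Thus (4.3) specializes along both families, for almost all $i$.

Along $(x_i)$, the left side has size at most $R$, by (c). Choose $\varpi\in\overline F$ with $|\varpi|=(R\rho)^{-1}$. The size bound says that $\varpi\tau_ac_a\in V$. Then $\varpi\tau_ac_a\in V'$, so the same bound holds along $(y_i)$. That is,
$$\mathrm d(u_a(y))\equiv\sum_tc_{at}(y)\,\mathrm d(u_t(y)),$$
where values at $y$ are taken through $\iota'$.

The geometric identities (4.2) also specialize. They give $\eta_a=\sum_tc_{at}(y)\eta_t$, where $\eta_a\in T_y^*X$ is the corresponding coordinate of the identity map or of some $A_{y'}$. The covectors $\eta_1,\dots,\eta_N$ form a basis. Choose $b$ with $\kappa(\eta_t(b))=\mathrm d(u_t(y))$ for $t\le N$. Then (4.1) holds.

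*Step 2. Bounding $b$.* Drop the index $i$. The point $y$ is defined over $L_k$, and $G_k$ permutes its preimages. So $\chi(\sigma)\sigma b$ also satisfies (4.1) for $\sigma\in G_k$. Consequently $\chi(\sigma)\sigma b-b$ lies in the $G_k$-stable lattice
$$\{w\in T_yX:\ \|w\|\le R\rho,\ \ \|A_{y'}w\|\le R\rho\text{ for all }y'\}.$$
Lemma 3.1 gives
$$\|A_{y'}b\|\le p^{k+c}R\rho.\tag{4.4}$$

*Step 3. Identifying $b$.* Write $\beta(T)=\sum a_nT^n$. By (3.2), $\mathrm da_n\equiv0$. Also $\mathrm d\theta=\kappa(\theta p^{-k})$. We may differentiate $y=\sum a_n\theta^n$ term by term, because $\mathrm d$ kills $p^e\mathcal O_{M(\theta)}$ for large $e$. We obtain $\mathrm dy\equiv\kappa(\theta p^{-k}\beta'(\theta))$, and therefore
$$\|b-\theta p^{-k}\beta'(\theta)\|\le R\rho.$$
Applying $A_{y'}$ and using (4.4) gives $p^k\|A_{y'}\beta'(\theta)\|\le R\rho\max\{p^{k+c},\|A_{y'}\|\}$, as required. ∎

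**Corollary 4.2.** *For every iterate $\varphi$ there is a proper closed subset $Z_\varphi\supset P$ with the following property. If an $L$-disc $\beta$ avoids $Z_\varphi$ and $\varphi^{-1}(\beta(0))\subset X(L)$, then*
$$\Theta_\beta(T):=\max_{\varphi(y')=\beta(T)}\|(D_{y'}\varphi)^{-1}\beta'(T)\|\le C_1\qquad(T\in\mathcal O).$$

*Proof.* Consider the characteristic polynomials, relative to $\varphi$, of the ratios of the projective coordinates. Let $Z_0$ contain $P$, the images under $\varphi$ of the coordinate hyperplane sections, and the zeros and poles of all nonzero coefficients of these polynomials.

An invertible analytic function on a disc has constant absolute value. So if $\beta$ avoids $Z_0$, the Newton polygons of these polynomials are constant along $\beta$. Pull back $\varphi$ along $\beta$ to get a finite étale cover of the disc. On each connected component of the cover, the coordinate ratios have constant absolute value. Thus one integral chart serves for the whole component.

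Take the characteristic polynomials of the $T$-derivatives of the chart coordinates on each component. They show that $\Theta_\beta(T)=\max_a|g_a(T)|^{1/n_a}$ for finitely many analytic functions $g_a$ on the closed disc and positive integers $n_a$. Hence $\Theta_\beta$ equals its supremum outside finitely many residue classes.

Suppose the corollary fails. For each proper closed $Z\supset Z_0$, choose a counterexample $\beta_Z$ avoiding $Z$. Choose a root of unity $w_Z$ of order prime to $p$ such that $\Theta_{\beta_Z}>C_1$ on its residue class. Choose $k_Z\ge k_0$ such that $\|(D\varphi)^{-1}\|\le p^{k_Z}$ over the whole disc. Put
$$x_Z=\beta_Z(0),\qquad y_Z=\beta_Z(w_Z\zeta_{p^{k_Z}}).$$
Use an ultrafilter containing all the sets $\{Z:Z\supset Z_1\}$. Then (a) holds. Condition (b) holds because $|u(x_Z)|=|u(y_Z)|$ once $Z$ contains the divisor of $u$. Condition (c) follows from (3.1) and (3.2). Proposition 4.1 now contradicts the choice of $w_Z$. ∎

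## 5. Proof of Theorem A

Lemma 2.1 supplies a place with $\ell<0$. Fix any such place. Replacing $\alpha$ by a preimage and enlarging $F$, we may assume $\alpha\in X(F)\setminus P$.

Suppose the preimage field is not deeply ramified. Its compositum $L$ with $F^{\rm ur}$ then satisfies (3.2) for some $R$.

**Inverse branches.** By smoothness and projectivity, all balls in $X$ of some fixed small radius are polydiscs, with uniformly bounded changes of metric. If $f(y)=x\notin P$, then $-\log\|\det D_yf\|=O(1+Y(x))$. The inverse function theorem therefore gives a constant $C>0$ such that the branch of $f^{-1}$ taking $x$ to $y$ is an analytic map
$$B(x,\varepsilon(x))\to B(y,1),\qquad\varepsilon(x)=e^{-C(1+Y(x))}.\tag{5.1}$$

Let $\Gamma\subset X$ be an algebraic curve over $F$ which is smooth at $\alpha$. Choose an injective analytic parametrization $\gamma$, over $F$, of a small neighbourhood of $\alpha$ in $\Gamma\setminus P$ by the closed unit disc. Take $\gamma(0)=\alpha$ and $\gamma'(0)\ne0$.

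For a backward orbit $(x_n)$ of $\alpha$, let $\gamma_n$ be the germ with $f^n\circ\gamma_n=\gamma$ and $\gamma_n(0)=x_n$. It is defined over $F(x_n)\subset L$. Write $D(r)=\{|T|<r\}$. Let $r_n\in(0,1]$ be the largest radius such that $\gamma_n$ converges on $D(r_n)$ and maps it into $B(x_n,1)$. The Schwarz lemma and (5.1) give
$$\|\gamma_n'(0)\|\le1/r_n,\qquad r_{n+1}\ge\varepsilon(x_n)r_n.\tag{5.2}$$
We will show that
$$\mathbb E\log(1/r_n)=o(n).\tag{5.3}$$

**Most discs avoid a given hypersurface.** Let $Z$ be a hypersurface section of $X$. The $d^n$ sets $\gamma_n(D(r_n))$ are pairwise disjoint. Indeed, if two of them meet, the two lifts agree at the same parameter, because $\gamma$ is injective. They then agree as germs at $0$, by étaleness and the identity theorem.

Each of these discs lies in a component of the curve $f^{-n}(\Gamma)$, whose degree is $O(d^nq^{-n})$. By Bézout, the components not contained in $Z$ meet $Z$ in $O(d^nq^{-n})$ points.

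A disc in any other component has its centre in $Z$. There are $O(q^{n(N-1)})=O(d^nq^{-n})$ such centres. To see this, intersect $Z$ with the pullbacks under $f^n$ of $N-1$ general hyperplanes through $\alpha$. Thus
$$\Pr\big(\gamma_n(D(r_n))\cap Z\ne\varnothing\big)=O_Z(q^{-n}).\tag{5.4}$$

**Distortion and degree.** Fix $m\ge1$, and choose $Z$ containing $Z_f,\dots,Z_{f^m}$. Suppose $\gamma_n(D(r_n))$ avoids $Z$. Choose $a\in F^\times$ with $|\pi|r_n\le|a|<r_n$, and put $\beta_k(T)=\gamma_{n+k}(aT)$. Then $\beta_0$ is an $L$-disc to which Corollary 4.2 applies.

Let $0\le k<m$. Suppose $\beta_k=x_{n+k}+\sum_{i\ge1}a_iT^i$ maps $D(s)$ into $B(x_{n+k},1)$, where $s\le1$. Then $\|\beta_k'\|\le C_1$ on $D(s)$. This is clear for $k=0$, and follows from Corollary 4.2 otherwise. Since $|i|\ge1/i$,
$$\|a_i\|s^i\le C_1s/|i|\le C_1s\,i.$$
This is the distortion–degree inequality: a disc with small derivative can be large only through terms of high degree. Shrinking the radius slightly suppresses those terms. On $D(se^{-1/m})$ we have
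$$\|\beta_k-x_{n+k}\|\le C_1s\,\sup_{i\ge1}ie^{-i/m}<C_1ms.$$
If $C_1ms\le\varepsilon(x_{n+k})$, then (5.1) shows that $\beta_{k+1}$ maps $D(se^{-1/m})$ into $B(x_{n+k+1},1)$.

Start with $s=(C_1m)^{-1}\min_{k<m}\varepsilon(x_{n+k})$ and apply this $m$ times. We obtain $r_{n+m}\ge|a|s/e$. Hence
$$\log\frac{r_n}{r_{n+m}}\le C\Big(1+\log m+\max_{k<m}Y(x_{n+k})\Big),$$
with $C$ independent of $m$ and $n$. By Lemma 2.2(1), the right side has expectation $O(m^{1/4})$.

On the exceptional event in (5.4), use (5.2) instead. By Cauchy–Schwarz and Lemma 2.2(1), the resulting contribution to the expectation tends to $0$ as $n\to\infty$. Therefore
$$\limsup_{n\to\infty}\mathbb E\log(r_n/r_{n+m})=O(m^{1/4}).$$
Summing along progressions of difference $m$ gives $\limsup_n n^{-1}\mathbb E\log(1/r_n)=O(m^{-3/4})$. Since $m$ is arbitrary, (5.3) follows.

**Conclusion.** Apply (5.3) to $N$ curves with linearly independent tangents at $\alpha$. Call the resulting radii $r_n^{(1)},\dots,r_n^{(N)}$. The inverse branch at $x_n$ multiplies the norm of the wedge of these tangents by $e^{-S_n}$. By (5.2),
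$$-\mathbb ES_n\le O(1)+\sum_{t=1}^N\mathbb E\log(1/r_n^{(t)})=o(n).$$
But $\mathbb ES_n=n\ell+O(1)$ with $\ell<0$. This contradiction proves Theorem A. ∎

## 6. Proof of Theorem B

Now $X=\mathbb P^1$. Write $f^\#=\|Df\|$ for the derivative in the chordal metric. Write $f=A/B$ with coprime $A,B\in\mathcal O_F[z]$, and let $\operatorname{Res}$ be their homogeneous resultant.

Every non-exceptional point of the finite set $P$ has an iterated preimage outside $P$. So almost every backward orbit of $\alpha$ leaves $P$, and it never returns. By (1.1) and transitivity of the different, a finite base change alters $\log\operatorname{dif}$ by a bounded amount. For part (1) we may therefore assume $\alpha\in\mathbb P^1(F)\setminus P$, enlarge $F$, and change coordinates.

### 6.1 The lower bound

There is nothing to prove unless $\ell<0$, which we assume in this subsection. Let $\xi$ be the Gauss point of the Berkovich line.

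**Lemma 6.1.** *After enlarging $F$ and changing coordinates, some iterate $g$ of $f$ has reduction of degree at least two and satisfies $\|g'\|_\xi<1$.*

*Proof.* The equilibrium measure on the Berkovich line is invariant, satisfies $f^*\mu=d\mu$, and has continuous potentials [FRL]. So the equalities in (2.2) show that $\ell$ is its Lyapunov exponent. Okuyama's formula [Ok] states that this exponent equals
$$\lim_{n\to\infty}\frac1{nd^n}\sum_{f^n(w)=w,\ (f^n)'(w)\ne0}\log|(f^n)'(w)|.$$
Since $\ell<0$, there are infinitely many attracting cycles. At most $2d-2$ of their basins contain a critical point.

By Rivera-Letelier ([RL, §4]; see also [Be, Chapter 9]), all but finitely many attracting cycles have an immediate basin consisting of rational open discs. The return map sends each such disc onto itself with degree at least two.

Choose such a disc whose basin contains no critical point. Normalize it to be $D(1)$, with periodic point $0$, and let $g$ be the return map. Its reduction has degree at least two. Since $g'$ has no zero or pole in $D(1)$, we have $\|g'\|_\xi=|g'(0)|<1$. ∎

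In the terms of [BI], the distortion of $g$ at $\xi$ is exactly $\log|g'(0)|$. The point $\xi$ is a repelling fixed point of $g$, so it lies in the Julia set.

**Lemma 6.2.** *For every $R\in p^{\mathbb Q}$ with $R\ge1$, there is $n_0$ such that every point in the backward orbit of $\alpha$ has a preimage $y$ of depth at most $n_0$ with $j(y)>R$.*

*Proof.* Take $C_1$ from Proposition 4.1, with $L=F^{\rm ur}$. Choose $k\ge k_0$ with $p^k>C_1$. Choose $\varphi=g^m$ with $\|\varphi'\|_\xi=\|g'\|_\xi^m<1/C_1$.

We claim that $\xi$ has an open neighbourhood $U$ such that, for every $x\in U\cap\mathbb P^1(\overline F)$, some point of $\{x\}\cup\varphi^{-1}(x)$ has $j>R$.

Suppose not. Index by pairs consisting of a neighbourhood of $\xi$ and a finite set of residue classes. Choose a counterexample $x_i$ in the neighbourhood. Choose a root of unity $w_i$, of order prime to $p$, outside the given classes. Use an ultrafilter containing the tails of this directed set, and take $\beta_i(T)=T$ and $y_i=w_i\zeta_{p^k}$.

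For $u\in\overline F(z)$, we have $|u(x_i)|\to\|u\|_\xi$, while $|u(y_i)|=\|u\|_\xi$ for almost all $i$. So the hypotheses of Proposition 4.1 hold. Since $\varphi$ has nonconstant reduction, almost every $y_i$ has an integral preimage $y'$ with $|\varphi'(y')|=\|\varphi'\|_\xi$. The proposition gives
$$\|\varphi'\|_\xi^{-1}\le C_1\max\{1,p^{-k}\|\varphi'\|_\xi^{-1}\},$$
contrary to the choices of $k$ and $m$. This proves the claim.

The preimages of every Berkovich point other than the classical exceptional points accumulate on the whole Julia set [FRL]. Thus the open sets $f^n(U)$ cover the complement of the exceptional set. Exceptional points are superattracting, so the backward orbit of $\alpha$ lies in a compact subset of that complement. Finitely many $f^n(U)$ therefore cover it. ∎

We next propagate large values of $j$. Suppose $x$ and $y=f(x)$ are integral. Then $|B(x)|\ge|\operatorname{Res}|$, and differentiating $B(x)y=A(x)$ gives
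$$B(x)^2\,\mathrm dy=(A'B-AB')(x)\,\mathrm dx.$$
Put $C_0=|\operatorname{Res}|^{-2}$. Comparing sizes gives
$$j(f(x))>C_0\quad\Longrightarrow\quad j(f(x))=f^\#(x)\,j(x).\tag{6.1}$$
Inverting either coordinate shows that (6.1) holds for all $x\in\mathbb P^1(\overline F)$.

Choose $R>C_0e^{T_0}$, with $T_0$ as in Lemma 2.2(3). Suppose a backward orbit has $j(x_0)>R$ and $\sup S_n\le T_0$. Induction using (6.1) gives $j(x_n)=j(x_0)e^{-S_n}$ for every $n$. So, starting from any point outside $P$ with $j>R$, the shift-invariant event
$$\mathcal G=\{\liminf n^{-1}\log j(x_n)\ge-\ell\}$$
has probability at least $\frac12$.

For a random backward orbit of $\alpha$, Lemma 6.2 now gives $\Pr(\mathcal G\mid x_0,\dots,x_n)\ge\frac12d^{-n_0}$ for every $n$. By Lévy's zero–one law, $\Pr(\mathcal G)=1$. Together with (3.1), this is the lower bound in part (1).

### 6.2 The upper bound

Here $\ell$ is arbitrary. The next argument is a shadowing version of the Krasner-type ramification bounds of Fontaine and Abbes–Saito.

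**Lemma 6.3.** *There is a constant $C$ such that every backward orbit of $\alpha$ satisfies, for $n\ge1$,*
$$\log\operatorname{dif}(F(x_n)/F)\le C+\max_{0\le i<k\le n}(S_i+S_{k-1}-2S_k).$$

*Proof.* Let $\Lambda_0\ge1$ be a Lipschitz constant for $f$. In integral charts, its $i$-th Taylor coefficient is bounded by $\Lambda_0^i$. Put $s_k=\Lambda_0^{-2}f^\#(x_k)$. Then
$$\operatorname{dist}(y,x_k)<s_k\ \Longrightarrow\ \operatorname{dist}(f(y),x_{k-1})=f^\#(x_k)\operatorname{dist}(y,x_k).\tag{6.2}$$

Let $M=F(x_n)$. Write $\mathcal O_M=\mathcal O_F[\theta]$, and let $Q$ be the minimal polynomial of $\theta$. Thus $\operatorname{dif}(M/F)=|Q'(\theta)|^{-1}$.

In an integral chart, write $x_k=X_k(\theta)$ with $X_k\in\mathcal O_F[t]$, taking $X_0=\alpha$ constant. The homogeneous equation expressing $f(X_k(t))=X_{k-1}(t)$ has integral coefficients and vanishes at $\theta$. It is therefore divisible by $Q$, and
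$$\operatorname{dist}(f(X_k(t)),X_{k-1}(t))\le|Q(t)|/|\operatorname{Res}|\qquad(t\in\mathcal O).$$

Put $\Phi(t)=\max_{1\le k\le n}\operatorname{dist}(X_k(t),x_k)/s_k$. Induction on $k$ using (6.2) shows that
$$\Phi(t)<1\ \Longrightarrow\ \Phi(t)\le W|Q(t)|,\tag{6.3}$$
where
$$W=\frac{\Lambda_0^2}{|\operatorname{Res}|}\max_{0\le i<k\le n}e^{S_i+S_{k-1}-2S_k}\ge1.$$

It remains to prove $W|Q'(\theta)|\ge1$. Suppose otherwise. Then $M\ne F$. Let $\theta'$ be a nearest other root of $Q$, and put $s=|\theta'-\theta|$. For $|t-\theta|<s$ we have $|Q(t)|=|Q'(\theta)||t-\theta|\le|Q'(\theta)|$.

The function $u\mapsto\sup_{|t-\theta|\le u}\Phi(t)$ is continuous on $[0,s]$ and vanishes at $0$. By (6.3), for $u<s$ it takes no value strictly between $W|Q'(\theta)|$ and $1$. Hence it is at most $W|Q'(\theta)|<1$ throughout $[0,s]$.

Applying (6.3) at $\theta'$ gives $\Phi(\theta')=0$. So the nontrivial $F$-embedding $\theta\mapsto\theta'$ of $M$ fixes its generator $x_n$, a contradiction. ∎

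Almost surely $S_n=n\ell+o(n)$. The bound in Lemma 6.3 is then $n\max\{0,-\ell\}+o(n)$. This completes the proof of part (1).

### 6.3 Root discriminants

Put $n_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. The fibre $f^{-n}(\alpha)$ is Galois-stable, so the local factorization of the discriminant gives
$$\frac1{d^n}\sum_{f^n(x)=\alpha}\log\operatorname{rd}K(x)=\log\operatorname{rd}K+\sum_{v\nmid\infty}n_v\,\mathbb E\log\operatorname{dif}(K_v(x_n)/K_v).$$
Only a fixed finite set of places contributes [B+, Theorems 3 and 8]. Each step of the tower has degree at most $d$, so (1.1) gives $\log\operatorname{dif}=O(n)$, uniformly in the backward orbit.

Divide by $n$, and apply part (1) and dominated convergence. The limit is
$$\sum_{v\nmid\infty}n_v\log^+|\lambda_f^{-1}|_v.$$
By Lemma 2.1, the archimedean places contribute nothing to $h(\lambda_f^{-1})$. So this sum equals $h(\lambda_f^{-1})=h(\lambda_f)$. The same lemma gives $h(\lambda_f)\ge\frac12\log d$. ∎
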